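# Delocalization at high energy in negatively curved random media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Schrödinger operators on simply connected manifolds of negative curvature, when the metric and the potential are random, smooth and statistically homogeneous. We show that, almost surely, the spectrum contains a half-line on which it is purely absolutely continuous, and that wave packets with energies in this half-line move ballistically. The disorder need not be small, and its correlations are arbitrary. This applies in particular to the continuum Anderson model on $\mathbb H^d$, $d\ge2$, at every coupling. The proof rests on the propagation of Lagrangian states during very long times.

## 1. Introduction

The object of this paper is the operator
$$H=-\Delta_g+V$$
on $X=\mathbb R^d$, $d\ge 2$, where $g$ is a complete metric of negative curvature and $V$ is a real potential. We call the pair $(g,V)$ a *medium*, and we take it at random.

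Since the work of Anderson [And], one expects waves in a homogeneous random medium to be localized when the disorder is strong compared with the energy, and to be extended otherwise, provided the space is large enough. For a continuum model, the second prediction takes a simple form: for a *fixed* law of the medium, the spectrum should be purely absolutely continuous above some energy. We shall prove this in negative curvature.

### Hypotheses on the medium

We consider a random triple $(g,V,x_*)$, where $x_*\in X$ is a marked point. Distances, balls and the volume $dx$ refer to $g$.

**Hypothesis 1 (Bounded geometry).** There are constants $\Lambda_j$ such that, almost surely, $g$ is complete, its sectional curvature is at most $-1$, and
$$|\nabla^j\mathrm{Riem}|+|\nabla^jV|\le\Lambda_j\qquad\text{for all }j\ge0.$$

The value $-1$ is only a normalization. A constant will be called *geometric* if it depends only on $d$ and the $\Lambda_j$.

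**Hypothesis 2 (Unimodularity).** Let $M(x,y)=M(g,V,x,y)\ge0$ be a measurable function which is unchanged when a diffeomorphism acts on its four arguments simultaneously. Then
$$\mathbb E\int_XM(x_*,y)\,dy=\mathbb E\int_XM(y,x_*)\,dy.\tag{1}$$

This is the *mass transport principle* (see [AL], [AB]). It expresses statistical homogeneity without reference to a group.

**Example 1.** Let $\Gamma$ be a cocompact torsion-free lattice of isometries of $\mathbb H^d$, let $w\in C_c^\infty(\mathbb H^d)$ be real, and let $(\omega_\gamma)_{\gamma\in\Gamma}$ be bounded i.i.d. real variables, for instance Bernoulli variables. The *continuum Anderson model* is
$$H=-\Delta+\sum_{\gamma\in\Gamma}\omega_\gamma\,w(\gamma^{-1}x).$$
Both hypotheses hold, with $x_*$ uniform in a fundamental domain.

**Example 2.** More generally, let $X$ be the universal cover of a closed manifold. Let $(g,V)$ satisfy Hypothesis 1, with $g$ uniformly equivalent to a periodic metric, and suppose its law $\mathbb P$ is invariant under the deck group. If $\mathcal F$ is a fundamental domain, (1) follows by unfolding for the normalized measure $d\mathbb P\,1_{\mathcal F}(x_*)\,dx_*$. The new law of $(g,V)$ is equivalent to $\mathbb P$.

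### Statement of the results

Write $B_*=B(x_*,1)$.

**Theorem 1.** *Under Hypotheses 1 and 2, there are geometric constants $E_0$ and $L$ such that*
$$\mathbb E\,\big\|1_{B_*}\operatorname{Im}(H-E-i\eta)^{-1}1_{B_*}\big\|^2\le E^{L}\qquad\text{for }E\ge E_0,\ 0<\eta\le1.\tag{2}$$
*Almost surely, the spectrum of $H$ contains $[E_0,\infty)$ and is purely absolutely continuous in $(E_0,\infty)$.*

The second result says that the whole of a wave packet escapes with positive speed.

**Theorem 2.** *Under the same hypotheses, let $I\subset(E_0,\infty)$ be a compact interval. There is $C_I$ such that, for $t\ge1$ and $1/t\le\varepsilon\le1$,*
$$\mathbb E\ \sup_f\ \frac1t\int_0^t\big\|1_{B(x_*,\varepsilon t)}\,e^{-i\tau H}1_I(H)f\big\|^2d\tau\le C_I\sqrt\varepsilon,$$
*where $f$ runs over the unit ball of $L^2(B_*)$.*

**Remark 1.** Hypothesis 1 alone is not enough. On $\mathbb H^d$, let $V$ be a function of the distance to one point, given by a typical sample of a smooth one-dimensional Anderson potential. Separation of variables reduces $H$ to short-range perturbations of a one-dimensional random operator, so that $H$ has no absolutely continuous spectrum [Kot].

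### Idea of proof

Let $\lambda=\sqrt E=1/h$. Estimate (2) says that a normalized quasimode of width $\eta$ has mass at most $h^{-L}\eta$ in a typical unit ball. The difficulty is that $\eta\to0$ while $h$ is fixed, so that even errors of size $O(h^\infty)$ matter.

We borrow our starting point from Ingremeau's description of distorted plane waves [Ing]. Under a hyperbolic flow, a Lagrangian state transverse to the stable directions can be propagated for arbitrarily long times with uniform bounds, and this propagation describes solutions of the stationary equation. We apply this to spherical waves, up to distances $T=h^{-C}$.

Suppose that a real quasimode is too concentrated near a point $o$. Testing it against a propagated Lagrangian state, we find that it is still large on a sizeable part of the spheres of radius about $T$. By a convexity estimate, it resembles there a *standing* spherical wave issued from $o$.

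Now two standing waves which reach the same point from different directions have a non-zero mutual flux through some cone, and quasimodes of small width cannot absorb this flux. Each point is therefore reached from essentially one direction. The points of concentration thus send out more mass than can be received, which contradicts (1).

### Relation to other works

Absolutely continuous spectrum for a non-decaying i.i.d. potential was first obtained on regular trees by Klein [Kle]. See also [ASW], [FHS], [AW13], [DS], and [AW12] for ballistic transport. These works use the recursion satisfied by the Green function of a tree. More recently, Becker and Oltman [BO] treated the hyperbolic square lattice, and the preprint [OAI] obtains an interval of purely absolutely continuous spectrum on $\mathbb Z^d$, $d\ge3$, for weak, independent and uniformly distributed potentials. These results concern discrete operators. Theorem 1 concerns an unbounded range of energies, requires no independence, and allows randomness in the principal part of $H$. It says nothing about low energies or about Euclidean space.

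On Hadamard manifolds, absolute continuity has been obtained under asymptotic conditions on the geometry [Kum], or under homogeneity or asymptotic harmonicity [BMP]. A typical random medium has none of these properties.

Besides [Ing], long-time WKB expansions in hyperbolic dynamics appear in [Bér] and [NZ]. The idea that near-extremal growth forces solutions to be locally rigid was suggested to us by [ASW]. We also use the multiplier method of Morawetz [Mw], a Calderón–Zygmund stopping argument, and the method of Kato [Kat] for lower bounds at infinity.

### Organisation of the paper

Section 2 constructs the spherical waves. In section 3 we state our main estimate, Theorem 3. Section 4 computes the flux between two standing waves, and section 5 proves Theorem 3. Theorems 1 and 2 are deduced in section 6.

## 2. Propagation of spherical waves

This section uses only Hypothesis 1. The letters $C,c$ denote positive geometric constants. Our expansions are truncated at an order $n$, to be chosen later. The constants implicit in $\lesssim$ and $O(\cdot)$ may depend on $n$, and $h$ is always small in terms of $n$, but $C$ and $c$ never depend on $n$. All estimates are uniform in the medium, in the points involved, and in $\eta$.

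### 2.1 Geometry of $X$

We write $|xy|$ for the distance and $[y,z]$ for the geodesic segment, and we set
$$(y,z)_x=|xy|+|xz|-|yz|.$$
Given a centre $o$, we put $r(y)=|oy|$ and denote by $\gamma_y$ the unit speed ray from $o$ through $y$. In polar coordinates, $dx=J\,dr\,d\theta$. We shall use the following standard consequences of the comparison theorems (see [BH] for the metric statements).

- **(G1)** $2\operatorname{dist}(x,[y,z])-C\le(y,z)_x\le2\operatorname{dist}(x,[y,z])$, and $\angle_x(y,z)\le Ce^{-(y,z)_x/2}$.
- **(G2)** $(y,z)_x\ge\min\{(y,z')_x,(z',z)_x\}-C$.
- **(G3)** For two rays from $o$, the ratio $\sinh(\frac12|\gamma(t)\gamma'(t)|)/\sinh t$ is non-decreasing, and $|\gamma(t)\gamma'(t)|\le Ce^{Ct}\angle(\gamma,\gamma')$.
- **(G4)** $\nabla^2r\ge g-dr^2$. There is a geometric $C_0\ge2$ such that $\Delta r\le C_0-1$ for $r\ge\frac12$, and $\operatorname{vol}B(x,t)\le Ce^{C_0t}$.

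### 2.2 An inclination lemma

Let $S_\alpha$ be the class of tensors which are $O(e^{-\alpha r})$ on $\{r\ge\frac12\}$, together with each of their covariant derivatives. The next lemma plays the role of the inclination lemma in [NZ] and [Ing].

**Lemma 1.** *We have $dr\in S_0$. Let $\alpha\in\{0,\frac12\}$, and let $\phi$ have bounded derivatives on $\{\frac12\le r\le1\}$. If $\partial_r\phi\in S_\alpha$, then $d\phi\in S_\alpha$.*

*Proof.* Admit the first assertion for the moment, and argue by induction on $j\geq1$ for $\Phi_j=\nabla^j\phi$. Differentiating $\langle\nabla r,\nabla\phi\rangle=\partial_r\phi$ $j$ times and commuting derivatives, we get
$$\nabla_{\partial_r}\Phi_j+\sum_{i=1}^j(\nabla^2r)_i\Phi_j=O(e^{-\alpha r}),$$
where $(\nabla^2r)_i$ acts on the $i$-th slot. Indeed, the remaining terms involve only $\nabla^j\partial_r\phi$ and $\Phi_1,\dots,\Phi_{j-1}$. Differentiating $j-1$ times shows in the same way that the contraction of $\Phi_j$ with $\partial_r$ is $O(e^{-\alpha r})$. By (G4),
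$$\tfrac12\partial_r|\Phi_j|^2\le-\tfrac34|\Phi_j|^2+O(e^{-2\alpha r}),$$
and Gronwall's lemma gives $\Phi_j=O(e^{-\alpha r})$.

As for the first assertion, $\nabla^2r$ is bounded by (G4). For $j\ge3$, differentiating $\frac12|\nabla r|^2=\frac12$ gives the same two relations for $\Phi_j=\nabla^jr$ with $\alpha=0$, the remaining terms involving only derivatives of $r$ of order less than $j$. ∎

### 2.3 Spherical waves

**Proposition 1.** *There are real functions $m>0$ and $s$ on $\{(o,x):|ox|\ge\frac12\}$, canonically determined by $(g,V,h,n)$, such that $m(o,x)=m(x,o)$ and the following holds. For fixed $o$, the function $e_o=me^{i\lambda s}$ satisfies*
$$(H-\lambda^2)e_o=qe_o,\qquad q\in h^nS_0,\tag{3}$$
*and*
$$d(s-r)\in h^2S_0,\qquad d\log(m^2J)\in hS_0,\qquad d\log J\in S_0.\tag{4}$$
*Moreover, $s-r=O(h^2r)$ and $\log(m^2J)=O(hr)$.*

*Proof.* As $X$ has no cut locus, the Hadamard coefficients $u_k(o,x)$ of $H$ are defined on all of $X\times X$, with $u_0=(r^{d-1}/J)^{1/2}$. They are symmetric in $(o,x)$ [Mor]. Hadamard's formal fundamental solution of $H-\lambda^2$ [Hör, §17.4] is
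$$\sum_kc_k\,u_k\,(r/\lambda)^{k+1-d/2}H^{(1)}_{k+1-d/2}(\lambda r),$$
with universal constants $c_k$. Expanding the Hankel functions, we obtain on $\{r>0\}$ a formal solution $e^{i\lambda r}\sum h^ka_k$, with $a_0=J^{-1/2}$. Each $a_k$ is a finite combination of the $u_j$ multiplied by powers of $r$, so it is symmetric.

Write formally $\sum h^ka_k=\exp\sum h^k\sigma_k$. The $\sigma_k$ are symmetric, they have bounded derivatives on $\{\frac12\le r\le1\}$, and $\sigma_0=-\frac12\log J$. The equation becomes
$$2\partial_r\sigma_0=-\Delta r,\qquad 2i\,\partial_r\sigma_{k+1}=\delta_{k0}V-\Delta\sigma_k-\sum_{j=0}^k\nabla\sigma_j\cdot\nabla\sigma_{k-j}.$$
Only derivatives of the $\sigma_j$ appear on the right. Hence Lemma 1 gives $d\sigma_k\in S_0$ for every $k$. It remains to put $\sigma=\sum_{k\le n}h^k\sigma_k$, $m=e^{\operatorname{Re}\sigma}$ and $s=r+h\operatorname{Im}\sigma$. ∎

We write $m(x)$ for $m(o,x)$ when the centre is clear. By (4) and (G4),
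$$|\nabla\log m|\le C\ \text{ in each variable},\qquad -C_0\le\partial_r\log m^2\le-\tfrac12.\tag{5}$$

The spherical wave provides a normal form for $H$. On $\{r\ge\frac12\}$, put
$$\tilde g=|\nabla s|^2g,\qquad d\mu=|\nabla s|^2m^2dx,\qquad Z=\tilde\nabla s,$$
and let $\operatorname{div}$ be the divergence with respect to $\mu$. The field $Z$ has unit length for $\tilde g$, so it lies in the kernel of $\tilde\nabla^2s=\nabla^2r+O(h^2)$. Using also the imaginary part of (3), we get
$$\tilde\nabla^2s\ge\tfrac12(\tilde g-ds^2),\qquad\operatorname{div}Z\in h^nS_0.\tag{6}$$
If $u=mv$ and $f=(H-\lambda^2)u$, the real part of (3) gives
$$\operatorname{div}\tilde\nabla v+\lambda^2v=F,\qquad F=|\nabla s|^{-2}\big(v\operatorname{Re}q-f/m\big).\tag{7}$$

### 2.4 Shadows

For $r(x)\ge1$ and a fixed $\rho\ge1$, the *shadow* of $x$ seen from $o$ is
$$\mathrm{Sh}(x,\rho)=\{y:\ r(y)\ge1,\ (y,o)_x\le\rho\}.$$
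By (G1),
$$(y,o)_x\le\rho\ \Longrightarrow\ r(y)\ge r(x)+|xy|-\rho\ \text{ and }\ |x\,\gamma_y(r(x))|\le\rho+C.\tag{8}$$
Let $\chi_\rho(t)=\min\{1,(\rho+1-t)_+\}$. If $r(x)\ge\rho+2$, we define the Lipschitz cut-off
$$\chi_{x,\rho}(y)=\chi_\rho\big(r(x)-r(y)\big)\,\chi_\rho\big(|x\,\gamma_y(r(x))|\big).$$
It is supported in $\mathrm{Sh}(x,C\rho)$ and equals $1$ on $\mathrm{Sh}(x,\rho-C)$. Since rays diverge exponentially, $|\nabla\chi_{x,\rho}(y)|\lesssim_\rho e^{-|xy|}$.

**Lemma 2.** *For $1\le T\le h^{-n/2}$, we have*
$$\int_{\mathrm{Sh}(x,\rho)}e^{-|xy|}m(y)^2dy\lesssim_\rho m(x)^2,\qquad\int_{\mathrm{Sh}(x,\rho)\cap\{r\le5T\}}m^2\lesssim_\rho T\,m(x)^2.$$
*In particular, $\int_{r\ge1}e^{-r}m^2\lesssim1$ and $\int_{1\le r\le5T}m^2\lesssim T$.*

*Proof.* If $y$ is in the shadow, $y_0=\gamma_y(r(x))$ is at bounded distance from $x$. By (4) and (5),
$$(m^2J)(y)\lesssim e^{|xy|/2}m(x)^2J(y_0).$$
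The points $y_0$ fill a set of bounded area in the sphere through $x$, so the first bound follows in polar coordinates.

For the second, let $\psi=\chi_{x,\rho+C}$. If $r(x)$ is too small for this to be defined, then $m(x)\gtrsim1$ and we take $\psi=\min\{1,(2r-1)_+\}$. In both cases $\int|Z\psi|\,d\mu\lesssim m(x)^2$. Integrating the divergence of $(6T-s)_+\psi Z$ and using (6), we obtain
$$\int_{s<6T}\psi\,d\mu\le6T\int|Z\psi|\,d\mu+O(Th^n)\int_{s<6T}\psi\,d\mu.$$
The last term can be absorbed, and $\{r\le5T\}\subset\{s<6T\}$. The final assertions are the case $r(x)=1$, $\rho=2$. ∎

### 2.5 Beams

By an *amplitude* centred at $o$, we mean a function $a$ supported in $\{1\le r\le5\}$ whose derivatives of all orders are bounded uniformly in $h$. The Lagrangian state $ae_o$ can be propagated to infinity.

**Lemma 3.** *For every amplitude $a$, there is a function $\beta$, supported in the union of the half-rays $\gamma_y([r(y),\infty))$ with $y\in\operatorname{supp}a$, such that*
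$$|\beta|+|\nabla\beta|\lesssim1,\qquad(H-\lambda^2)(\beta e_o)=\lambda ae_o+O(h^nm).$$

*Proof.* With $\mathcal D=\Delta+2\nabla\sigma\cdot\nabla$, we have
$$(H-\lambda^2)(\beta e_o)=(-2i\lambda\partial_r\beta-\mathcal D\beta+q\beta)e_o.$$
Solve $-2i\partial_r\beta_0=a$ and $-2i\partial_r\beta_{k+1}=\mathcal D\beta_k$, with $\beta_k=0$ for $r\le1$. If $\partial_r\beta_k\in S_{1/2}$, then $\beta_k$ is bounded, and $d\beta_k\in S_{1/2}$ by Lemma 1. As $\mathcal D$ has no term of order zero, $\mathcal D\beta_k\in S_{1/2}$ and the induction continues. Take $\beta=\sum_{k\le n}h^k\beta_k$. ∎

These states detect any approximate solution, even if a cone of directions is forbidden. We write $\|\cdot\|_\Omega$ for the norm of $L^2(\Omega)$.

**Lemma 4.** *Let $|x_0b|\ge10$ and let $u\in H^2(X)$ be real. There are $o\in B(x_0,1)$ and an amplitude $a$ centred at $o$, supported in $\{\angle_o(\cdot,b)\ge\pi/3\}$, such that*
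$$\|u\|_{B(x_0,1)}\lesssim h^{-d}\Big|\int uae_o\Big|+h\|u\|_{B(x_0,9)}+h\|(H-\lambda^2)u\|_{B(x_0,9)}.$$

*Proof.* We use semiclassical calculus in a ball of fixed radius and for bounded times [Zwo]. Let $P=h^2H-1$, and let $\mathcal R$ be the sum of the last two terms in the statement.

For every covector $\xi$, one of $\pm\xi$ makes an angle at least $\pi/2$ with the direction of $b$. We can thus choose compactly supported pseudodifferential operators $A_\pm$ with $A_++A_-=I$ microlocally near the unit covectors over $\overline B(x_0,1)$. We take them microsupported over $B(x_0,2)$, in the set where $||\xi|-1|<1/10$ and $\pm\xi$ makes an angle larger than $\pi/3$ with that direction. By ellipticity,
$$\|u\|_{B(x_0,1)}\lesssim\sum_\pm\|A_\pm u\|_{B(x_0,1)}+\mathcal R.$$

Let $\chi\in C_c^\infty(B(x_0,9))$ equal $1$ on $B(x_0,8)$, and let $\zeta\in C_c^\infty((1,2))$ have integral $1$. For $|t|\le2$, Egorov's theorem gives $A_\pm e^{itP/h}[P,\chi]=O(h^\infty)$. By Duhamel's formula,
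$$A_\pm u=A_\pm\int\zeta(t)e^{\pm itP/h}\chi u\,dt+O_{L^2}(\mathcal R).$$
There are no conjugate points, so the microlocalized propagator has a WKB kernel with phase $\mp(|oy|^2/4t+t)$. By stationary phase in $t$, the operator acting on $\chi u$ has kernel
$$h^{-(d-1)/2}a_\pm(o,y)e^{\mp i\lambda|oy|}+O(h^\infty),$$
where $a_\pm(o,\cdot)$ is an amplitude with the required support. We choose $o$ and the sign so that the integral against $u$ is nearly maximal. Since $u$ is real, we may conjugate this integral. Finally, the factor $e^{i\lambda r}/e_o$ can be included in the amplitude. ∎

## 3. Concentration of quasimodes

### 3.1 Weighted norms

Fix $K=C_0+3$ and $p=2C_0+2$, and let $0<\eta\le1$. For real $u\in H^2(X)$, write $f=(H-\lambda^2)u$ and
$$\|u\|_{x,b}^2=\int_Xe^{-K(y,b)_x}\big(u^2+\eta^{-2}f^2\big)(y)\,dy.$$
This norm discounts the region which, seen from $x$, lies in the direction of $b$. For $b=x$ the weight is $1$. Moving $x$ or $b$ by a distance $t$ changes the norm by a factor at most $e^{Kt}$. We define
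$$N(x)=\sup_{b\in X,\ u\ne0}\frac{\|u\|^2_{B(x,1)}}{\|u\|^2_{x,b}},\qquad\mathcal N(x)=\Big(\int_Xe^{-p|xy|/2}N(y)^pdy\Big)^{1/p}.$$

**Lemma 5.** *We have $h^4\eta^2\lesssim N\lesssim\mathcal N\lesssim1$ and $\mathcal N(y)\le e^{|xy|/2}\mathcal N(x)$. Moreover,*
$$\int_{B(x,1)}\big(u^2+h^2|\nabla u|^2\big)\lesssim\mathcal N(x)\|u\|^2_{x,b}.\tag{9}$$
*Given $o$, let $d\nu=e^{-K(y,b)_o}(u^2+\eta^{-2}f^2)\,dy$, a measure of mass $\|u\|^2_{o,b}$. Then, for all $x,y$ and $t\ge0$,*
$$\|u\|^2_{x,b}=e^{K(x,b)_o}\int e^{-K(y,o)_x}d\nu(y),\qquad\int_{t\le|ox|\le t+1}e^{-K(y,o)_x}dx\lesssim1.\tag{10}$$
*Under Hypothesis 2, $\mathbb E\,\mathcal N(x_*)^p\lesssim\mathbb E\,N(x_*)^p$.*

*Proof.* Clearly $N\le e^{2K}$, and a fixed bump function gives the lower bound. Averaging over unit balls gives
$$\|u\|^2_{B(x,2)}\lesssim\int_{B(x,3)}N(y)\|u\|^2_{y,b}\,dy\lesssim\mathcal N(x)\|u\|^2_{x,b}.$$
Hence $N\lesssim\mathcal N$. Estimate (9) follows, because $h^2\|\nabla u\|^2_{B(x,1)}\lesssim\|u\|^2_{B(x,2)}+h^4\|f\|^2_{B(x,2)}$.

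The identity in (10) comes from $(y,b)_x+(x,b)_o=(y,o)_x+(y,b)_o$. By (8), the points $x$ of the shell with $(y,o)_x\le j$ lie in a ball of radius $j+C$. The inequality in (10) follows since $K>C_0$. The remaining assertions follow from the definition of $\mathcal N$, from $p/2>C_0$ and from (1). ∎

### 3.2 Statement of the main estimate

**Theorem 3.** *Under Hypotheses 1 and 2, there are geometric constants $h_0$ and $L$ such that*
$$\mathbb E\,N(x_*)^p\le(h^{-L}\eta)^p\qquad\text{for }0<h\le h_0,\ 0<\eta\le1.$$

### 3.3 Strategy of proof

We use the scales
$$\ell=Q\log(1/h),\qquad R=C_1\ell,\qquad T=e^{C_2R}.$$
The geometric constants $C_1$, and then $C_2$, are taken large enough for sections 4 and 5. The geometric constant $Q\ge14d$ is chosen in section 5.4. Thus $T$ is a fixed negative power of $h$, and we finally choose $n$ such that $h^n\le T^{-2}$.

**Definition 1.** We say that $x$ *carries a standing wave issued from $o$* if $|ox|>T/2$ and there are a real $u\in H^2(X)$, a point $b$ and real numbers $A,\alpha$ such that
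$$\|u\|_{B(x,1)}=1,\qquad\eta\|u\|^2_{x,b}<T^{-1},\qquad\mathcal N(x)\|u\|^2_{x,b}<e^\ell,\qquad(o,b)_x>T,\tag{11}$$
$$\big\|u-A\,m(o,\cdot)\cos\big(\lambda s(o,\cdot)+\alpha\big)\big\|_{H^1(B(x,R))}<T^{-1/20}.\tag{12}$$

The inequalities are strict, so $o,b,A,\alpha$ and $u$ (before normalization) may be restricted to countable dense sets. The events defined in these terms are therefore measurable.

We shall show that the standing waves carried by a point all come from nearly the same direction (Proposition 2), and that a point where $N$ is large emits many of them (Proposition 3). Both statements are deterministic.

## 4. The flux between two standing waves

**Proposition 2.** *If $x$ carries standing waves issued from $o$ and from $o'$, then $\angle_x(o,o')\le e^{-\ell}$.*

*Proof.* Suppose the angle is larger. Write $\Phi=\lambda s+\alpha$ and $\psi=Am\cos\Phi$, and use primes for the objects attached to $o'$. By (11) and (12), both $|A|m(x)$ and $|A'|m'(x)$ are comparable to $1$.

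*Choice of a cone.* By (G1), the segment $[o,o']$ passes within distance $\ell+C$ of $x$. Parametrize it at unit speed by $\gamma(t)$, towards $o'$, with $\gamma(0)$ the point closest to $x$. Since $d\ge2$, there is a parallel unit normal field $\mathbf n$ along it. Put $y_t=\exp_{\gamma(t)}(\ell\,\mathbf n(t))$.

The angles at $\gamma(t)$ between $y_t$ and $o$ or $o'$ are right angles. By (G1),
$$\big|(r-r')(y_t)-(r-r')(\gamma(0))-2t\big|\le C.$$
So $r-r'$ changes by at least $1$ between $y_0$ and $y_{t_0}$, for some geometric $t_0$. By (4), the gradient of $\Phi'-\Phi-\lambda(r'-r)$ is $O(h)$, so $\Phi'-\Phi$ changes by at least $\lambda-O(h\ell)>2\pi$. We thus find a point $y=y_t$ with
$$\sin(\Phi'-\Phi)(y)=1,\qquad|xy|\le3\ell,\qquad(o,o')_y\ge2\ell-C.$$

Let $\chi=\chi_{y,1}$, defined with respect to $o$, and let $z\in\operatorname{supp}\chi$. Then $(z,o)_y\le C$, and (G2) gives $(z,o')_y\le C$. Therefore
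$$(o,o')_z=(o,o')_y+2|yz|-(z,o)_y-(z,o')_y\ge2\ell-C.$$
Also $(z,o)_x$ and $(z,o')_x$ are at most $6\ell+C$. Using (G1), (G2) and the last condition in (11), we obtain on $\operatorname{supp}\chi$
$$|\nabla r-\nabla r'|\le h^2,\qquad(z,b)_x\le7\ell,\qquad(z,b')_x\le7\ell.\tag{13}$$

*Upper bound for the flux.* By Green's formula, (13) and (11),
$$\Big|\int\nabla\chi\cdot(u'\nabla u-u\nabla u')\Big|=\Big|\int\chi\,(u'f-uf')\Big|\le2e^{7K\ell}T^{-1}.$$
Next apply (9), and (10) with centre $x$. With (13) and (11), they give
$$\int_{\operatorname{supp}\chi\cap\{t\le|xz|\le t+1\}}\big(u^2+h^2|\nabla u|^2\big)\,dz\lesssim e^{t/2}\mathcal N(x)\,e^{7K\ell}\|u\|^2_{x,b}\le e^{t/2+C\ell},$$
and the same holds for $u'$. On this shell $|\nabla\chi|\lesssim e^{3\ell-t}$. So the complement of $B(x,R)$ contributes $O(e^{C\ell-R/2})$ to the flux. Inside $B(x,R)$ we use (12), together with $\|\psi\|_{H^1(B(x,R))}\lesssim e^{CR}$. We conclude that
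$$\mathcal I:=\int_{B(x,R)}\nabla\chi\cdot(\psi'\nabla\psi-\psi\nabla\psi')=O\big(e^{C\ell-R/2}+e^{CR}T^{-1/20}\big).\tag{14}$$

*Lower bound for the flux.* By (4), (5) and (13), on $\operatorname{supp}\chi$ we have
$$\psi'\nabla\psi-\psi\nabla\psi'=AA'mm'\big(\lambda\sin(\Phi'-\Phi)\nabla r+O(1)\big).$$
The function $\partial_r\chi$ is non-negative, has integral at least $c$, and is supported in a ball $B(y,C)$. In this ball $\nabla(\Phi'-\Phi)=O(h)$, so the sine is at least $\frac12$.

The support of $\chi$ lies in a shadow of $y$ seen from $o$, and in one seen from $o'$. Lemma 2 and the Cauchy–Schwarz inequality then give $\int|\nabla\chi|\,mm'\lesssim m(y)m'(y)$. Hence
$$|\mathcal I|\ge|AA'|\,m(y)m'(y)\,\big(c\lambda-O(1)\big)\gtrsim e^{-C\ell},$$
where we used (5) and $|xy|\le3\ell$. This contradicts (14) if $C_1$, and then $C_2$, are large. ∎

## 5. Proof of Theorem 3

Let $\kappa\ge1$ be independent of $h$ and $\eta$. We call $x_0$ a *source* if $N_0=N(x_0)$ satisfies
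$$N_0\ge T^2\eta,\qquad\mathcal N(x_0)\le\kappa N_0,\qquad\frac1T\int_{1\le|x_0x|\le4T}\mathcal N(x)^pm(x_0,x)^2dx\le(\kappa N_0)^p.\tag{15}$$
Let $G(x_0)$ be the set of points $x$ such that $T-1\le|x_0x|\le2T+1$, $\mathcal N(x)\ge h^{14d}N(x_0)$, and $x$ carries a standing wave issued from a point of $B(x_0,1)$. In this section, implicit constants and the threshold on $h$ may depend on $\kappa$.

**Proposition 3.** *If $x_0$ is a source, then $T^{-1}\int_{G(x_0)}m(x_0,x)^2dx\gtrsim h^{4d}$.*

The proof occupies sections 5.1 to 5.3.

### 5.1 Propagation of the concentration

Choose $u$ and $b$ with $\|u\|^2_{B(x_0,1)}=N_0$ and $\|u\|_{x_0,b}\lesssim1$. Moving $b$ by a bounded distance, we may assume $|x_0b|\ge10$. By (15) and Lemma 5,
$$\eta\lesssim T^{-2}\sqrt{N_0},\qquad\|u\|_{B(x_0,9)}\lesssim\sqrt{N_0},\qquad\|f\|_{B(x_0,9)}\lesssim\eta.$$
Lemma 4 provides a point $o$ and an amplitude $a$ such that $|\int uae_o|\gtrsim h^d\sqrt{N_0}$. We take $o$ as our centre. By (5), $m(o,x)$ and $m(x_0,x)$ are comparable when $|x_0x|\ge2$.

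Write $\mathcal C(\vartheta)=\{x:\angle_o(x,b)\ge\vartheta\}$, and let $\mathcal C$ be the $2$-neighbourhood of $\mathcal C(\pi/8)$. By (G1), $(x,b)_o\le C$ on $\mathcal C$. In particular $\|f\|_{\mathcal C}\lesssim\eta$. With $\nu$ as in Lemma 5, so that $\nu(X)\lesssim1$, set for $r(x)\ge1$
$$U(x)=\frac{\mathcal N(x)}{N_0},\qquad Y(x)=\frac1{m(x)^2}\int e^{-K(y,o)_x}d\nu(y),\qquad w(x)=\frac{\|u\|_{B(x,1)}}{\sqrt{N_0}\,m(x)}.$$
The functions $U$ and $Y$ vary by bounded factors on unit balls. For $x\in\mathcal C$, (9) and (10) give
$$\|u\|^2_{x,b}\lesssim m^2Y,\qquad\int_{B(x,1)}\big(u^2+h^2|\nabla u|^2\big)\lesssim N_0\,m^2\,UY,\qquad w^2\lesssim UY.\tag{16}$$

Let $d\varpi=T^{-1}m^2dx$ on $\{1\le r\le3T+2\}$. By Lemma 2, (10), (15) and Hölder's inequality,
$$\int(1+Y+U^p)\,d\varpi\lesssim1,\qquad\int_{\mathcal C}w^{4/3}d\varpi\lesssim\Big(\int U^2d\varpi\Big)^{1/3}\Big(\int Yd\varpi\Big)^{2/3}\lesssim1.\tag{17}$$

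Let $\beta$ be given by Lemma 3. It is supported in $\mathcal C(\pi/3)$. Let $\zeta$ be a fixed smooth function equal to $1$ on $(-\infty,\frac54]$ and to $0$ on $[\frac74,\infty)$. We pair the equation $(H-\lambda^2)u=f$ with $\zeta(r/T)\beta e_o$ and integrate by parts. The commutator with $\zeta(r/T)$ produces a term $O(\lambda m/T)$. Setting $\mathcal A=\mathcal C(\pi/4)\cap\{T\le r\le2T\}$ and averaging over unit balls, we obtain
$$\lambda h^d\sqrt{N_0}\lesssim\lambda\sqrt{N_0}\int_{\mathcal A}w\,d\varpi+h^nT\sqrt{N_0}+\eta\sqrt T.$$
The last two terms are $O(T^{-1}\sqrt{N_0})$, so $\int_{\mathcal A}w\,d\varpi\gtrsim h^d$.

By (17) and Hölder's inequality, $\varpi(\mathcal A\cap\{w\ge h^{d+1}\})\gtrsim h^{4d}$. By Markov's inequality, the set
$$G_1=\{x\in\mathcal A:\ w\ge h^{d+1},\ U\le h^{-5d},\ Y\le h^{-5d}\}$$
still satisfies $\varpi(G_1)\gtrsim h^{4d}$.

Let $x\in G_1$. By (16), $U(x)\gtrsim h^{7d+2}$, so that $\mathcal N(x)\ge h^{14d}N_0$. Moreover,
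$$\|u\|^2_{x,b}\,/\,\|u\|^2_{B(x,1)}\lesssim h^{-7d-2}N_0^{-1},\qquad(o,b)_x=2r(x)-(x,b)_o>T.$$
Since $12d+2<14d\le Q$, the function $u/\|u\|_{B(x,1)}$ satisfies (11). It remains to prove (12) on most of $G_1$.

### 5.2 Bound on the tangential derivatives

We first remove the region where $UY$ is too large. Let $\Theta=T^{1/3}$. If $r(x)$ is an integer in $[10,3T]$, put
$$\Omega(x)=\{y\ne o:\ |x\,\gamma_y(r(x))|<1\},$$
and call $x$ *bad* if $U(x)>\Theta$ or $\nu(\Omega(x))>\Theta\,m(x)^2$.

We go through these spheres by increasing radius. On each, we select a maximal family of bad points whose sets $\Omega$ are disjoint from each other and from those already selected. The selected points $x_j$ are $1$-separated, hence finite in number. Using (17) for the first kind of bad point and disjointness for the second, we get
$$\sum_jm(x_j)^2\lesssim T\Theta^{-p}+\Theta^{-1}\lesssim T^{-1/3}.\tag{18}$$

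Take a Lipschitz function $0\le\varphi_0\le1$, supported in $\mathcal C(\pi/8)\cap\{10\le r\le3T\}$, equal to $1$ on $\mathcal C(\pi/6)\cap\{11\le r\le\frac52T\}$, and such that $|\nabla\varphi_0|\lesssim e^{-r}+T^{-1}$. Set
$$\varphi=\varphi_0\,\big(1-\max_j\chi_{x_j,2}\big),$$
with $\varphi=\varphi_0$ if there is no bad point.

**Lemma 6.** *If $\varphi(y)\ne0$, then $U(y)\lesssim\Theta$ and $Y(y)\lesssim\Theta$.*

*Proof.* Suppose that $x=\gamma_y(k)$ is bad for some integer $k\in[10,r(y)]$. Then $\Omega(x)$ meets some $\Omega(x_j)$ with $r(x_j)\le k$. By (G3), $|x_j\,\gamma_y(r(x_j))|<2$. Hence $\chi_{x_j,2}(y)=1$, a contradiction. So none of these points is bad, and in particular $U(y)\lesssim\Theta$.

By (8) and (G3), for $i\in\mathbb N$ the set $\{z:(z,o)_y\le i\}$ lies in $\Omega(\gamma_y(k))$ with $k=\lfloor r(y)-i-C\rfloor$, provided $k\ge10$. By (5), its $\nu$-measure is then $\lesssim\Theta e^{C_0i}m(y)^2$. If $k<10$ the same bound holds, because $\nu(X)\lesssim1\lesssim e^{C_0i}m(y)^2$. We sum over $i$ with the weights $e^{-Ki}$. ∎

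Write $u=mv$, and let $\nabla^\perp v=\tilde\nabla v-(Zv)Z$. Lengths being measured with $\tilde g$, consider the vector field
$$\mathcal J=2(Zv)\tilde\nabla v+\big(\lambda^2v^2-|\tilde\nabla v|^2\big)Z.$$
By (7),
$$\operatorname{div}\mathcal J=2\tilde\nabla^2s(\tilde\nabla v,\tilde\nabla v)+2F\,Zv+\big(\lambda^2v^2-|\tilde\nabla v|^2\big)\operatorname{div}Z.$$
We integrate against $\varphi\,d\mu$ and use (6):
$$\int\varphi|\nabla^\perp v|^2d\mu\lesssim\int\big(|\nabla\varphi|+h^n\varphi\big)\big(\lambda^2u^2+|\nabla u|^2\big)\,dx+\|f\|_{\mathcal C}\Big(\int\varphi\,|Zv|^2d\mu\Big)^{1/2}.$$

By (16) and Lemma 6, the integral of $\lambda^2u^2+|\nabla u|^2$ over a unit ball meeting $\{\varphi\ne0\}$ is $\lesssim\lambda^2\Theta^2N_0m^2$. The gradient of $\varphi$ vanishes almost everywhere on $\{\varphi=0\}$. On $B(y,1)$, the factor $|\nabla\varphi|+h^n\varphi$ is bounded by a constant times
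$$e^{-r(y)}+T^{-1}1_{r(y)\le4T}+\sum_je^{-|x_jy|}1_{\mathrm{Sh}(x_j,C)}(y).$$
By Lemma 2 and (18), this function has bounded integral against $m^2dy$ on $\{r\ge1\}$. Therefore
$$\int\varphi\,|\nabla^\perp v|^2d\mu\lesssim\lambda^2\Theta^2N_0+\eta\lambda\Theta\sqrt{TN_0}\lesssim\lambda^2T^{2/3}N_0.\tag{19}$$

### 5.3 Appearance of standing waves

For $x\in G_1$, (G1) shows that $\varphi_0=1$ on $B(x,10R)$. Let $G_2$ be the set of $x\in G_1$ such that
$$\varphi=1\text{ on }B(x,10R),\qquad\int_{B(x,10R)}\big(m^2|\nabla^\perp v|^2+f^2\big)\le T^{-1/6}N_0\,m(x)^2.\tag{20}$$

If $B(x,10R)$ meets the support of $\chi_{x_j,2}$, then by (5)
$$m(x)^2\lesssim e^{CR}\int_{B(x,10R+1)\cap\mathrm{Sh}(x_j,C)}m^2.$$
By Fubini's theorem, Lemma 2 and (18), the first condition in (20) fails on a set of $\varpi$-measure $O(e^{CR}T^{-1/3})$. By Fubini's theorem, (19) and $\|f\|^2_{\mathcal C}\lesssim N_0$, the second condition removes a further set of measure $O(e^{CR}T^{-1/6})$. Thus $\varpi(G_2)\gtrsim h^{4d}$ if $C_2$ is large.

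Fix $x\in G_2$, and let $\mathcal T_t$ be the flow of $Z$. It increases $s$ by $t$. By (6), for $t\ge0$ it expands the vectors tangent to the level sets of $s$ by a factor between $e^{t/2}$ and $e^{Ct}$. Let $\Sigma$ be a coordinate disc of small fixed radius in $\{s=s(x)-3R\}$, centred at $\mathcal T_{-3R}(x)$. Then
$$B(x,2R)\subset\{\mathcal T_t(\theta):\ 0\le t\le6R,\ \theta\in\Sigma\}\subset B(x,10R).$$
The first inclusion holds because a path of length $2R$ starting at $x$ projects along the flow to a path of length $O(Re^{-R/4})$.

In the coordinates $(t,\theta)$, write $d\mu=m(x)^2\,\jmath\,dt\,d\theta$. By (5) and (6),
$$e^{-CR}\le\jmath\le e^{CR},\qquad\partial_t\log\jmath=\operatorname{div}Z,\qquad|\partial_\theta\log\jmath|\lesssim1+h^ne^{CR}.$$
Equation (7) reads
$$\partial_t^2v+\lambda^2v=F-(\operatorname{div}Z)\,\partial_tv-\jmath^{-1}\partial_\theta\cdot(\jmath\,\mathsf G\,\partial_\theta v),$$
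where the matrix $\mathsf G$ satisfies $e^{-CR}\le\mathsf G\le C$.

Put $\delta=T^{-1/12}\sqrt{N_0}$. By (20), (16), Lemma 6 and $h^n\le T^{-2}$, the functions $\partial_\theta v$, $F$ and $(\operatorname{div}Z)\partial_tv$ are $O(e^{CR}\delta)$ in $L^2(dt\,d\theta)$. Let $\bar v(t)$ be the average of $v(t,\cdot)$ against a fixed probability density in $C_c^\infty(\Sigma)$. Poincaré's inequality and an integration by parts in $\theta$ give
$$v-\bar v=O_{L^2}(e^{CR}\delta),\qquad\bar v''+\lambda^2\bar v=O_{L^2}(e^{CR}\delta).$$

Solving this differential equation, we find real numbers $A,\alpha$ such that $\psi=Am\cos(\lambda s+\alpha)$ satisfies
$$\|u-\psi\|_{B(x,2R)}\lesssim e^{CR}\delta\,m(x).$$
In particular $|A|\lesssim\Theta\sqrt{N_0}+e^{CR}\delta$. By (3) and (20), the function
$$(H-\lambda^2)(u-\psi)=f-A\operatorname{Re}(e^{i\alpha}qe_o)$$
obeys the same bound as $u-\psi$. By elliptic regularity, so does the norm of $u-\psi$ in $H^1(B(x,R))$, with a larger $C$.

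We divide by $\|u\|_{B(x,1)}\ge h^{d+1}\sqrt{N_0}\,m(x)$. The error becomes $O(e^{CR}T^{-1/12})$, which gives (12) if $C_2$ is large. Hence $G_2\subset G(x_0)$, and Proposition 3 is proved. ∎

### 5.4 End of the proof of Theorem 3

Let $\mathcal M=\mathbb E\,N(x_*)^p$, which is positive and finite. Since $T$ is a fixed negative power of $h$, it is enough to rule out $\mathcal M\ge4(T^2\eta)^p$. Assume this inequality.

By (1), the symmetry of $m$ and Lemmas 2 and 5, the left side of the last condition in (15), taken at $x_0=x_*$, has expectation $\lesssim\mathcal M$. So does $\mathcal N(x_*)^p$. We can therefore choose $\kappa$, independently of $h$ and $\eta$, so that the failure of each of the three conditions in (15) contributes at most $\mathcal M/4$ to $\mathbb E\,N(x_*)^p$. Define
$$M(x_0,x)=T^{-1}N(x_0)^p\,m(x_0,x)^2\ 1\{x_0\text{ is a source and }x\in G(x_0)\}.$$
Proposition 3 gives
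$$\mathbb E\int M(x_*,x)\,dx\gtrsim h^{4d}\mathcal M.\tag{21}$$

Now fix $x$. By Proposition 2 and (G1), any two points $x_0$ with $M(x_0,x)>0$ make an angle at most $2e^{-\ell}$ at $x$. By (G3), they all lie in one shadow $\mathrm{Sh}(z,2)$ seen from $x$, with $|xz|=c\ell$. Using the symmetry of $m$, Lemma 2 with centre $x$, and (5), we obtain
$$\int M(x_0,x)\,dx_0\lesssim h^{-14dp}\,\mathcal N(x)^p\,m(x,z)^2\lesssim h^{cQ/2-14dp}\,\mathcal N(x)^p.$$
The constant $c$ comes from (G3) only. We choose $Q$ so that $cQ/2\ge14dp+5d$. Then (1) and (21) give $h^{4d}\mathcal M\lesssim h^{5d}\mathcal M$, which is false for small $h$. ∎

## 6. Spectrum and transport

Let $E_0=h_0^{-2}$, $E=\lambda^2\ge E_0$ and $\mathsf R=(H-E-i\eta)^{-1}$. The upper bounds of section 3.1 extend to complex $u$ by separating real and imaginary parts.

### 6.1 Absolute continuity

We have $\|u\|^2_{x,x}=\|(\eta\operatorname{Im}\mathsf R)^{-1/2}u\|^2$. Hence
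$$\eta\,\|1_{B(x,1)}\operatorname{Im}\mathsf R\,1_{B(x,1)}\|\le N(x),$$
and Theorem 3 gives (2).

We conclude as in [Kle]. Let $I\subset(E_0,\infty)$ be a bounded open interval. By Fatou's lemma, almost surely, $\int_I\|1_{B_*}\operatorname{Im}\mathsf R\,1_{B_*}\|^2dE$ stays bounded along some sequence $\eta\to0$. For every $f\in L^2(B_*)$, the Poisson regularizations of the spectral measure of $f$ are then bounded in $L^2(I)$ along this sequence. So this measure has a density in $I$.

Apply (1) with $M(x,y)$ the indicator that this boundedness fails for $B(y,1)$. We see that, almost surely, it holds for almost every $y$. The functions supported in these balls span a dense subspace, so the spectrum is purely absolutely continuous in $I$.

### 6.2 Absence of gaps

We need a lower bound at infinity, which we prove by Kato's method.

**Lemma 7.** *Let $\lambda$ be larger than a geometric constant. Let $u$ be real, with $(H-\lambda^2)u=0$ for $r>2$ and*
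$$\int_{t\le r\le t+1}\big(u^2+|\nabla u|^2\big)=O(e^{-2t}).$$
*Then $u=0$ for $r>2$.*

*Proof.* View $w=J^{1/2}u$ as a function of $r$ with values in $L^2(d\theta)$. It satisfies
$$w''-L_rw+\lambda^2w=q_0w,$$
where $q_0$ is bounded by (4), and $\langle L_rw,w\rangle$ is the integral against $d\theta$ of the squared tangential gradient. By (G4), $L_r'\le-2L_r\le0$.

For $k\ge0$, let $w_k=r^kw$ and
$$\mathcal E_k=\|w_k'\|^2+\Big(\lambda^2-1+\frac{k(k+1)}{r^2}\Big)\|w_k\|^2-\langle L_rw_k,w_k\rangle.$$
A computation gives
$$\mathcal E_k'=\frac{4k}r\|w_k'\|^2+2\langle(q_0-1)w_k,w_k'\rangle-\frac{2k(k+1)}{r^3}\|w_k\|^2-\langle L_r'w_k,w_k\rangle.$$
Thus $\mathcal E_k'+\mathcal E_k\ge0$ for $r>2$ if $\lambda$ is large, uniformly in $k$. The same inequality holds for $\mathcal E=\mathcal E_0+\|w\|^2$. Moreover,
$$r^{-2k}\mathcal E_k=\mathcal E+\frac kr\big(\|w\|^2\big)'+\Big(\frac{2k^2+k}{r^2}-1\Big)\|w\|^2.$$

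Suppose that $w(r_1)\ne0$ for some $r_1>2$. Then $\mathcal E_k(r_1)>0$ for some large $k$, and so $\mathcal E_k>0$ on $[r_1,\infty)$. As $\|w\|^2$ is integrable, its derivative is non-positive at arbitrarily large $r$. At such a point the last identity gives $\mathcal E>0$. From there on, $e^r\mathcal E$ is bounded below by a positive constant, which contradicts the decay assumption. ∎

Decrease $h_0$ so that the lemma applies. Fix $\lambda^2\ge E_0$ and take $o=x_*$. Constants may now depend on $\lambda$. For $t\in\mathbb N$, let $\mathcal N_t$ be the function $\mathcal N$ with $\eta=e^{-3t}$. By (1), Lemma 5 and Theorem 3,
$$\mathbb E\sum_te^{2pt}\int_{B(o,t+3)}\mathcal N_t^p\lesssim\sum_te^{(C_0-p)t}<\infty.$$
So, almost surely, $\mathcal N_t=O(e^{-2t})$ on $B(o,t+2)$.

On this event, suppose that $\lambda^2$ is not in the spectrum. Let $f\in L^2(B(o,2))$ be real and $u=(H-\lambda^2)^{-1}f$. For $y\in\operatorname{supp}f$ we have $(y,o)_x\ge2r(x)-4$. With $\eta=e^{-3t}$, (10) therefore gives
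$$\int_{t-1\le r\le t+2}\|u\|^2_{x,o}\,dx\lesssim\|u\|^2+e^{(6+C_0-2K)t}\|f\|^2=O(1).$$
By (9), $u$ satisfies the assumptions of Lemma 7, so it vanishes outside $B(o,2)$.

Thus $(H-\lambda^2)^{-1}$ restricts to a compact, self-adjoint and injective operator on $L^2(B(o,2))$. An eigenvector of this restriction is a compactly supported eigenfunction of $H$, which is impossible by unique continuation.

Each $E\ge E_0$ is therefore almost surely in the spectrum. Taking a countable dense set of energies completes the proof of Theorem 1. ∎

### 6.3 Proof of Theorem 2

Constants may now depend on $I$. Put $\eta=1/t$, $\psi=1_I(H)f$, $B=B(x_*,\varepsilon t)$ and
$$u_E=\operatorname{Im}\mathsf R\,\psi=\frac12\int_{\mathbb R}e^{-\eta|\tau|}e^{i\tau(E-H)}\psi\,d\tau.$$
By Plancherel's theorem, the time average to be estimated is $\lesssim\eta\int_{\mathbb R}\|u_E\|_B^2\,dE$. Let $I'\subset(E_0,\infty)$ be a compact neighbourhood of $I$. The energies outside $I'$ contribute $O(\eta^3)$.

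For $E\in I'$, define $\mathcal N$ with $\lambda^2=E$, so that $\mathbb E\,\mathcal N(x_*)^2\lesssim\eta^2$, and let
$$\mathcal B_E=\{x:\ \mathcal N(x)>\eta/\sqrt\varepsilon\}.$$
We have $\|u_E\|_{x_*,x_*}=\|\mathsf R\psi\|$ and $\int\|\mathsf R\psi\|^2dE\le\pi/\eta$. Summing (9) and (10) over $O(\varepsilon t)$ shells, with $o=b=x_*$, we get
$$\eta\int_{I'}\|u_E\|^2_{B\setminus\mathcal B_E}\,dE\lesssim\eta\cdot\frac\eta{\sqrt\varepsilon}\cdot\varepsilon t\cdot\frac1\eta=\sqrt\varepsilon.$$

It remains to treat $\mathcal B_E$. Let $k_E$ be the kernel of $1_I(H)\operatorname{Im}\mathsf R$. If $u$ is the image of a unit vector under this operator, then $\|u\|_{x,x}\le1/\eta$ and $\|(H-E)^ju\|\lesssim_j1$ for $j\ge1$. Elliptic regularity and Lemma 5 give $|u(x)|^2\lesssim\eta^{-2}\mathcal N(x)$, that is,
$$\int|k_E(x,y)|^2dy\lesssim\eta^{-2}\mathcal N(x).$$
By the Cauchy–Schwarz inequality and (1),
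$$\mathbb E\sup_f\|u_E\|^2_{\mathcal B_E}\le\mathbb E\int_{\mathcal B_E}\int_{B_*}|k_E(x,y)|^2dy\,dx\lesssim\eta^{-2}\,\mathbb E\big[\mathcal N(x_*)1_{\mathcal B_E}(x_*)\big]\lesssim\frac{\sqrt\varepsilon}\eta.$$
Multiplying by $\eta$ and integrating over $I'$ ends the proof. ∎
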